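\documentclass[12pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tt}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\kk}{\mathsf k}
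\newcommand{\inv}{\mathrm{inv}}
\newcommand{\proj}{\mathrm{proj}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\title{A Sharp Structure Theorem for\\ Almost Stationary Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group of real rank at least two. Gekhtman, Machado,
Solan and Yifrach proved an effective Nevo--Zimmer dichotomy for measures that
are $\eps$-almost stationary under the heat kernel. Their error is
$|\log\eps|^{-c}$, and they proposed $\eps^c$ as the target. We prove the
dichotomy with an error linear in $\eps$, which is optimal.

The result holds for every admissible step measure, with no moment condition,
and both alternatives are strengthened. In the first, the measure is close in
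total variation to an exactly invariant measure. In the second, there is an
almost equivariant map to a flag variety with exponentially small error, so that
free actions are covered. We also decompose every almost stationary measure into
an invariant part and a projective part, with the optimal remainder
$O(\eps\log(1/\eps))$. As an application, a quotient of the symmetric space of
infinite volume has injectivity radius at least $c\log t$ somewhere in the ball
of radius $t$. The previous bound was $c\log\log\log\log t$.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

Let a Lie group $G$ act on a space $X$, and let $\mu$ be a probability measure
on $G$. A probability measure $\nu$ on $X$ is \emph{stationary} if
$\mu*\nu=\nu$. Every compact $G$-space carries such a measure, whether or not it
carries an invariant one. In higher rank, flag varieties account for the
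difference between the two notions.

\begin{theorem}[Nevo--Zimmer \cite{NZ}]\label{thm:NZ}
Let $G$ be a connected simple Lie group with finite centre and real rank at
least two, and let $\mu$ be admissible. If an ergodic stationary measure $\nu$
is not invariant, then $(X,\nu)$ has a measurable equivariant map to $G/Q$ for
some proper parabolic subgroup $Q$.
\end{theorem}

In applications, $\nu$ is usually a limit of the averages
\begin{equation}\label{eq:cesaro}
\nu_n=\frac1n\sum_{i=1}^n\mu^{*i}*\delta_{x_0},
\end{equation}
and one would like to describe $\nu_n$ itself. Gekhtman, Machado, Solan and
Yifrach \cite{GMSY} call $\nu$ \emph{$\eps$-almost stationary} if
$\norm{\mu*\nu-\nu}\le\eps$ in total variation. This holds for $\nu_n$ with
$\eps=2/n$. When $\mu$ is the heat kernel, they prove the following alternative
for every $\eta\in[0,1]$ \cite[Theorem~1.10]{GMSY}. Either the unit ball of $G$
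moves the law of a given Lipschitz observable by
$O(|\log\eps|^{-c}+\eta^{1/4})$ in Wasserstein distance, or, on a set of measure
at least $\eta$, a bounded piece of the stabiliser lies near a parabolic
subgroup. The precision in the second case is at best a negative power of
$\log|\log\eps|$.

Three problems are raised in \cite[Remarks~1.3, 1.12 and \S1.5]{GMSY}: to obtain
a rate polynomial in $\eps$, to find a statement with content for free actions,
and to allow other step measures. We solve all three, and the rate turns out to
be linear. Theorem~\ref{thm:main} is the precise form of the following
statement.

\begin{theorem}[Sharp quantitative Nevo--Zimmer, informal]
Let $G$ and $\mu$ be as in Theorem~\ref{thm:NZ}, and let $\nu$ be $\eps$-almost
stationary. For all $R\ge2$ and $\eta\in[0,1]$, one of the following holds.
\begin{itemize}
\item \emph{(Invariance)} The measure $\nu$ is within $CR^b\eps+8\eta$ of an
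invariant measure in total variation.
\item \emph{(Projective factor)} On a set of measure at least $\eta$, some map
from $X$ to the flag varieties of $G$ commutes, up to an error $e^{-R}$, with
every element of norm at most $R$.
\end{itemize}
\end{theorem}

\subsection{Context}

To our knowledge, \cite{GMSY} is the only earlier effective form of
Theorem~\ref{thm:NZ}. We take from it the formulation of the problem, and the
first step of passing to a measure almost invariant under a minimal parabolic
subgroup, which in the exact case is due to Furstenberg \cite{Fu}. After that
step, \cite{GMSY} quantifies the argument of \cite{NZ}, and a logarithm is lost
in replacing the pointwise ergodic theorem.

Our argument uses no ergodic averages. It is modelled on the product structure
of leafwise measures and the high entropy method of Einsiedler and Katok
\cite{EK}. Entropy arguments have been used to find projective factors of smooth
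actions by Brown, Rodriguez Hertz and Wang \cite{BRW}, and the high entropy
method was applied to discrete subgroups in higher rank by Fr\k{a}czyk and Lee
\cite{FL}. The use of singular diagonal elements goes back to the factor theorem
of Margulis \cite{Ma}. These results are qualitative, and our proof does not
invoke them or Theorem~\ref{thm:NZ}.

\subsection{Admissible measures and almost equivariant factors}

From now on $G$ is a connected simple Lie group with finite centre and real rank
$r\ge2$. A probability measure $\mu$ on $G$ is \emph{admissible} if some
convolution power is not singular with respect to Haar measure, and $\supp\mu$
generates a dense subsemigroup. A \emph{$G$-space} is a countably generated
measurable space with a jointly measurable action, for example a separable
metric space with a continuous action. For measures, $\norm\cdot$ is the total
variation norm.

Put $\norm g=\norm{\Ad g}$ and $G_R^{\|}=\{g:\norm g\le R\}$. Let $\Qq$ be the
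space of maximal proper parabolic subgroups. It is a disjoint union of $r$ flag
varieties, and we give it the metric $d$ fixed in Section~\ref{sec:notation}.

\begin{definition}[Almost equivariant factor]\label{def:factor}
A measurable set $W\subset X$ \emph{has an $R$-factor} if there is a measurable
map $\pi:X\to\Qq$ such that
\[
d\bigl(\pi(gx),g\pi(x)\bigr)\le e^{-R}
\qquad\text{for all }x\in W\text{ and }g\in G_R^{\|}.
\]
\end{definition}

\begin{remark}[Stabilisers and free actions]
If $\gamma\in G_R^{\|}$ fixes $x\in W$, then $\gamma^{-1}$ moves $\pi(x)$ by at
most $e^{-R}$. So $\gamma$ is within $O(e^{-R})$ of the subgroup $\pi(x)$ in a
left-invariant metric. Thus an $R$-factor is an $(R,O(e^{-R}))$-projective
factor in the sense of \cite[Definition~1.7]{GMSY}. Unlike that notion, it is a
real constraint on a free action: a set with an $R$-factor has measure
$O(R^{-c})$ for every invariant probability measure
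(Lemma~\ref{lem:exclusive}).
\end{remark}

\subsection{The main theorem}

\begin{theorem}[Linear dichotomy]\label{thm:main}
Let $\mu$ be admissible. There are constants $b=b(G)$ and $C=C(G,\mu)$ such that
the following holds. Let $\eps>0$, and let $\nu$ be an $\eps$-almost stationary
probability measure on a $G$-space $X$. Then there is a finite $G$-invariant
measure $\nu_\inv\ge0$ such that, for every $R\ge2$, some set $W$ with an
$R$-factor satisfies
\begin{equation}\label{eq:main}
\norm{\nu-\nu_\inv}\le CR^b\eps+8\,\nu(W).
\end{equation}
In particular, for every $\eta\in[0,1]$, either
\begin{enumerate}
\item $\norm{g\nu-\nu}\le2CR^b\eps+16\eta$ for all $g\in G$, or
\item a set of $\nu$-measure at least $\eta$ has an $R$-factor.
\end{enumerate}
\end{theorem}

For fixed $R$ the error is $O(\eps+\eta)$. The choice $R=\eps^{-1/(2b)}$ gives
the error $O(\eps^{1/2}+\eta)$ in (a), against a factor in (b) whose scale is a
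power of $1/\eps$ and whose precision is exponentially small in that scale.

The next theorem accounts for all of the mass. It should be compared with
\cite[Theorem~9.2]{GMSY}, where the bounds involve a number of iterated
logarithms that grows with the required accuracy.

\begin{theorem}[Decomposition]\label{thm:decomp}
In Theorem~\ref{thm:main}, put $\nu_\proj=(\nu-\nu_\inv)_+$ and
$p=\norm{\nu_\proj}$. Then $\nu_\proj\le\nu$,
\[
\norm{\nu-\nu_\inv-\nu_\proj}\le C\eps\log(2+1/\eps),
\qquad \norm{\mu*\nu_\proj-\nu_\proj}\le\eps,
\]
and there is a set $W$ with a $(p/\eps)^c$-factor such that
$\nu_\proj(X\setminus W)\le Cp^{1-c}\eps^c$. Here $c=c(G)\in(0,1)$.
\end{theorem}

\begin{remark}[On the rate]
Appendix~\ref{app} shows that the linear dependence on $\eps$ and on $\eta$ is
optimal, that $R^b$ cannot be replaced by $o(R)$, and that the logarithm in
Theorem~\ref{thm:decomp} is necessary. It also shows that the nonsingularity
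assumption on $\mu$ cannot be dropped. We do not determine the best values of
$b$ and $c$.
\end{remark}

\subsection{Methods: convexity in place of ergodic averages}

Write $\nu$, after averaging over a maximal compact subgroup, as an approximate
integral of an almost equivariant family $(\lambda_\xi)$ indexed by $G/P$.
Choose $\xi$ uniformly, choose $x$ according to $\lambda_\xi$, and let $\omega_x$
be the conditional law of $\xi$ given $x$. The proof has four steps.

\emph{Product structure.} A bounded convex functional of the family is almost
preserved by a singular element. This forces near equality in Jensen's
inequality, and so $\omega_x$ is nearly a product measure in certain charts of
$G/P$.

\emph{Swaps.} It follows that $\omega_x\otimes\omega_x$ is almost unchanged when
two points exchange one of their coordinates. In higher rank these exchanges act
locally transitively on pairs of opposite flags. Hence, unless $\nu$ overlaps an
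invariant measure, two samples from $\omega_x$ nearly coincide in some $G/Q$.

\emph{The factor.} The image of $\omega_x$ in $G/Q$ then has an approximate
atom, whose position defines $\pi(x)$. Up to here all losses are polynomial.

\emph{Linearisation.} Subtract from $\nu$ an almost nearest invariant measure.
The positive and negative parts of the difference are again almost stationary,
and they have little overlap with invariant measures. We apply the first three
steps to them after normalising their mass. This turns the polynomial bound into
a linear one.

\subsection{Applications and outlook}

\begin{corollary}\label{cor:inj}
Suppose $G$ has trivial centre. There is $c=c(G)>0$ such that the following
holds for every discrete subgroup $\Gamma$, with $\mathcal M=K\backslash
G/\Gamma$ the associated locally symmetric space.
\begin{enumerate}
\item If $\mathcal M$ has infinite volume and $o\in\mathcal M$, then for all
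large $t$ the ball of radius $t$ about $o$ contains a point of injectivity
radius at least $c\log t$.
\item If $\mathcal M$ has finite volume $V\ge1/c$, then the points of
injectivity radius less than $c\log\log V$ have volume at most $V(\log V)^{-c}$.
\end{enumerate}
\end{corollary}

The qualitative statements are due to Fr\k{a}czyk and Gelander \cite{FG} and to
Ab\'ert et al.\ \cite{ABB}. The previous rates, from \cite{GMSY2}, are a fourfold
logarithm of $t$ in (a), and a proportion $O((\log^*V)^{-1/8})$ at fixed radius
in (b). Better rates than (b) are known for congruence covers of a fixed compact
arithmetic manifold \cite{ABB}.

We do not know whether the exceptional mass in Theorem~\ref{thm:decomp} can be
made $O_R(\eps)$ for an $R$-factor, nor whether $\log t$ is optimal in (a).

\subsection{Organisation of the paper}

Section~\ref{sec:notation} contains preliminaries, and
Section~\ref{sec:furst} constructs the family $(\lambda_\xi)$. The four steps
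above occupy Sections~\ref{sec:product} to~\ref{sec:final}.
Corollary~\ref{cor:inj} is proved in Section~\ref{sec:inj}.

\section{Definitions and notation}\label{sec:notation}

Implied constants may depend on $G$ and $\mu$, and on compact sets and smooth
measures chosen independently of $X$. They never depend on $X$ or on measures on
$X$. Constants in exponents depend only on $G$. The letters $c,C$ may change
value from line to line.

\subsection*{Geometric and root-theoretic notation}

For the structure theory see \cite{Kn}. Fix an Iwasawa decomposition $G=KAN$ and
the associated inner product on $\fg$. Let $P=MAN$ be the minimal parabolic
subgroup, $\bar N$ the opposite of $N$, $\Delta$ the simple roots, and $\rho$
the half-sum of the positive roots with multiplicity. Let $(H_\alpha)$ be the
basis of $\fa$ dual to $\Delta$. We write $s_\alpha$ for the simple reflections,
$w_0$ for the longest element of the Weyl group, and $\ell$ for its length. Haar
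measure on $G$ is $\vol$, and $m_K,m_M$ are Haar probability measures.

Let $|g|$ be the distance from $K$ to $gK$ in $G/K$, and put
$D_L=\{g:|g|\le L\}$. We have $\norm g=\norm{g^{-1}}$ and $\log\norm g\asymp|g|$.

Let $B=G/P$, with $K$-invariant probability measure $\omega$. For
$\alpha\in\Delta$, let $P_\alpha$ and $Q_\alpha$ be the standard parabolic
subgroups whose Levi factors have simple roots $\{\alpha\}$ and
$\Delta\setminus\{\alpha\}$ respectively. The image of $\xi\in B$ in $G/Q_\alpha$
is $\xi_\alpha$. We embed $\Qq=\bigsqcup_\alpha G/Q_\alpha$ in $\fg$ by
$kQ_\alpha\mapsto\Ad(k)H_\alpha$, and let $d$ be the Euclidean distance. Then
$K$ acts isometrically, and every $g$ is $e^{C(1+|g|)}$-bi-Lipschitz. Two points
of $B$ are \emph{opposite} if they form a pair in the open dense orbit
$\Oo=G\cdot(P,w_0P)\subset B^2$.

For nonzero $f$ in a fixed finite-dimensional space of real-analytic
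vector-valued functions on the connected group $K$, we have
\begin{equation}\label{eq:sublevel}
m_K\{k:\norm{f(k)}\le s\sup\norm f\}\ll s^c\qquad(s>0);
\end{equation}
see \cite[Proposition~3.4]{KM}. If $kP=\exp(Y)P$ with $Y\in\bar\fn$, the
coordinates of $Y$ are quotients of analytic functions of $k\in K$. Hence, as in
the proof of \cite[Lemma~4.2]{GMSY},
\begin{equation}\label{eq:tail}
\omega\{\exp(Y)P:Y\in\bar\fn,\ \norm Y\le R\}\ge1-O(R^{-c}).
\end{equation}

\subsection*{Defect, overlap and property (T)}

For a finite signed measure $\beta$ on $X$, put
$\df(\beta)=\norm{\mu*\beta-\beta}$. Then
\begin{equation}\label{eq:lattice}
\df(\beta_\pm)\le\df(\beta).
\end{equation}
Indeed $\mu*\beta_+\ge(\mu*\beta)_+$, so
$(\beta_+-\mu*\beta_+)_+\le(\beta-\mu*\beta)_+$. A signed measure of total mass
zero has twice the norm of its positive part, and \eqref{eq:lattice} follows.

The \emph{overlap} of a probability measure $\nu$ is
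\[
\ov(\nu)=\sup\{\norm{\nu\wedge m}:m\ge0\text{ is $G$-invariant},\ \norm m\le1\}.
\]
It is $1$-Lipschitz in $\nu$. For any probability measure $\mu'$ on $G$ we have
$\ov(\nu)\le\ov(\mu'*\nu)$, because
$\mu'*(\nu\wedge m)\le(\mu'*\nu)\wedge m$.

Put $\bar\mu=\sum_{n\ge1}2^{-n}\mu^{*n}$, so that
$\norm{\bar\mu*\beta-\beta}\le2\df(\beta)$. The convolution of two bounded
integrable functions is continuous, so some power of $\mu$ dominates a positive
multiple of $\vol$ on an open set. Since $\supp\mu$ generates a dense semigroup,
$\bar\mu$ dominates a positive multiple of $\vol$ on every compact set.

The group $G$ has property (T) \cite{BHV}. Thus, in any unitary representation
without invariant vectors, $\norm v\ll\sup_{g\in D_1}\norm{gv-v}$, and averaging
by $\bar\mu$ has norm at most some $\theta_\mu<1$. Part (a) below uses the square
root of a density, as in \cite{Ne,GMSY2}.

\begin{lemma}\label{lem:T}
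\begin{enumerate}
\item Let $\beta\ge0$ have mass at most $1$, and suppose
$\norm{g\beta-\beta}\le t$ for all $g\in D_1$. Then there is an invariant
$m\ge0$ with $\norm m\le1$ and $\norm{\beta-m}\ll\sqrt t$.
\item Let $m\ge0$ be finite and invariant, let $0\le f\le1$, and suppose
$\df(fm)\le\eps$. Let $\bar f$ be the conditional expectation of $f$ on the
invariant functions. Then
\[
\norm{f-\bar f}_{L^2(m)}^2\ll\eps,\qquad
\norm{f-\bar f}_{L^1(m)}\ll\eps\log(2+\norm m/\eps).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $t\le1$. The average $\beta_1$ of $\beta$ over $D_1$ is within
$t$ of $\beta$. It is absolutely continuous with respect to a quasi-invariant
measure, namely the convolution of $\beta$ with a positive density. Let $v$ be
the square root of its density. In the corresponding unitary representation,
$\norm{gv-v}^2\le\norm{g\beta_1-\beta_1}\le3t$ for $g\in D_1$. So the projection
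$v_0$ of $v$ to the invariant vectors has $\norm{v-v_0}\ll\sqrt t$. Take $m$ with
density $|v_0|^2$.

(b) Let $\mathcal A$ denote averaging by $\bar\mu$, so that
$\norm{\mathcal Af-f}_1\le2\eps$. Then
\[
(1-\theta_\mu)\norm{f-\bar f}_2^2\le\langle f-\mathcal Af,f-\bar f\rangle\le2\eps.
\]
Also $\norm{f-\bar f}_1\le\norm{f-\mathcal A^jf}_1+\norm{\mathcal A^j(f-\bar f)}_1
\le2j\eps+\theta_\mu^j\norm m$. Choose the least $j\ge0$ with
$\theta_\mu^j\norm m\le\eps$.
\end{proof}

\section{Furstenberg decomposition for admissible measures}\label{sec:furst}

\begin{definition}
A \emph{$\tau$-family} is a measurable $K$-equivariant family
$(\lambda_\xi)_{\xi\in B}$ of probability measures on $X$ such that
\begin{equation}\label{eq:family}
\norm{g\lambda_\xi-\lambda_{g\xi}}\le(1+|g|)\tau\qquad(g\in G,\ \xi\in B).
\end{equation}
Its \emph{barycentre} is $\bar\nu=\int\lambda_\xi\,d\omega(\xi)$.
\end{definition}

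\begin{theorem}\label{thm:furst}
Let $\nu$ be $\eps$-almost stationary, with $0<\eps\le1$. There is a
$\tau$-family with $\tau\ll\eps^{1/3}$ such that
$\norm{\bar\nu-m_K*\nu}\le\tau$ and $\ov(\bar\nu)\le\ov(\nu)+\tau$.
\end{theorem}

Fix a $K$-bi-invariant probability measure $\mu_0$ with smooth compactly
supported density. By the Iwasawa decomposition, $\mu_0=m_K*\sigma$ for a smooth
compactly supported probability measure $\sigma$ on $S=AN$. Right $K$-invariance
gives $\mu_0^{*n}=m_K*\sigma^{*n}$.

\begin{lemma}\label{lem:folner}
For $s\in S\cap D_1$ and $n\ge1$, we have
$\norm{s\sigma^{*n}-\sigma^{*n}}\ll n^{-1/2}$.
\end{lemma}

\begin{proof}
Let $H:S\to\fa$ be the natural homomorphism. Let $w_n=s_1\cdots s_n$, where the
$s_i$ are independent with law $\sigma$. The mean of $H(s_i)$ is the Lyapunov
vector of $\mu_0$, so it lies in the open Weyl chamber
\cite[Theorem~10.9]{BQ}.

The matrices $\Ad(s_i^{-1})|_\fn$ are bounded and triangular, with diagonal
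entries $e^{-\gamma(H(s_i))}$ for positive roots $\gamma$. An entry of their
product is a sum of $n^{O(1)}$ terms. Each term is a product of $O(1)$
off-diagonal entries and $O(1)$ factors $\exp(-\sum_{i\in I}\gamma(H(s_i)))$,
where the intervals $I$ cover all but $O(1)$ indices. By Hoeffding's inequality,
applied to all intervals, $\norm{\Ad(w_n^{-1})|_\fn}\ll e^{-cn}$ outside an event
of probability $O(e^{-cn})$. Hence, for $u\in N$,
\begin{equation}\label{eq:unip}
\norm{u\sigma^{*(n+1)}-\sigma^{*(n+1)}}
\le\EE\norm{(w_n^{-1}uw_n)\sigma-\sigma}\ll e^{-cn}(1+\norm{\log u}).
\end{equation}

The walk $H(w_j)$ in $\fa$ has a smooth step density, so a bounded translation
changes its law by $O(j^{-1/2})$ in total variation \cite{Li}. We can therefore
couple two copies $w,w'$ of $w_j$ so that $u=w'^{-1}sw$ lies in $N$ with
probability $1-O(j^{-1/2})$. On that event $\norm{\log u}\le e^{Cj}$. Now
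\eqref{eq:unip} gives
\[
\norm{s\sigma^{*(j+n+1)}-\sigma^{*(j+n+1)}}\ll j^{-1/2}+e^{Cj-cn}.
\]
Take $j$ to be a small multiple of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:furst}]
We first pass to a bi-invariant step measure by a randomised stopping time, as
in \cite{Wi}. Write $\bar\mu=t\mu_0+\beta$ with $0<t<1$ and $\beta\ge0$. The
measure $\mu'=t\sum_{j\ge0}\beta^{*j}*\mu_0$ is a right $K$-invariant
probability measure, and
\[
\nu-\mu'*\nu=\sum_{j\ge0}\beta^{*j}*(\nu-\bar\mu*\nu)
\]
has norm at most $2\eps/t$. Put $\nu'=m_K*\nu$ and $\mu_1=m_K*\mu'$. Since
$\mu'*\nu=\mu'*\nu'$, we obtain
\[
\norm{\mu_1*\nu'-\nu'}\ll\eps,\qquad
\ov(\nu')\le\ov(\mu'*\nu')\le\ov(\nu)+O(\eps).
\]

Now $\mu_1=t\mu_0+(1-t)\mu_2$ for a $K$-bi-invariant probability measure
$\mu_2$. Since $(G,K)$ is a Gelfand pair, $\mu_0$ and $\mu_2$ commute. Put
$n=\lceil\eps^{-2/3}\rceil$ and
\[
\lambda=\sum_{j=0}^n\binom njt^j(1-t)^{n-j}\,
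m_M*\sigma^{*j}*\mu_2^{*(n-j)}*\nu'.
\]
Then $m_K*\lambda=\mu_1^{*n}*\nu'$ is within $O(n\eps)=O(\eps^{1/3})$ of $\nu'$.
As $M$ normalises $S\cap D_1$, Lemma~\ref{lem:folner} gives
$\norm{s\lambda-\lambda}\ll n^{-1/2}$ for $s\in S\cap D_1$.

The group $S$ acts simply transitively on $G/K$, so any $s\in S$ is a product of
$\lceil|s|\rceil$ elements of $S\cap D_1$. Since $\lambda$ is $M$-invariant,
$\norm{p\lambda-\lambda}\ll(1+|p|)\eps^{1/3}$ for all $p\in P$. Define
$\lambda_{kP}=k\lambda$. Writing $gk=k'p$, where $|p|=|g|$, we obtain
\eqref{eq:family}.
\end{proof}

\section{Quantitative product structure}\label{sec:product}

Until the end of Section~\ref{sec:factor}, fix a $\tau$-family with
$0<\tau\le1/2$. Define a probability measure $\PP$ on $B\times X$, and
disintegrate it over $X$:
\[
d\PP(\xi,x)=d\lambda_\xi(x)\,d\omega(\xi)=d\omega_x(\xi)\,d\bar\nu(x).
\]
We fix a version of the probability measures $\omega_x$ defined for all $x$.
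With $J_g=d(g\omega)/d\omega$, condition \eqref{eq:family} gives
\begin{equation}\label{eq:joint}
\norm{g\PP-J_g(\xi)\PP}\le(1+|g|)\tau.
\end{equation}
For a complex measure $\theta$ on $B$, put
$\Lambda\theta=\int\lambda_\xi\,d\theta(\xi)$. Then
\begin{equation}\label{eq:Lambda}
\norm{g\Lambda\theta-\Lambda(g\theta)}\le(1+|g|)\tau\norm\theta.
\end{equation}
For smooth measures $\theta=f\omega$ on $B$ and $\Theta=f'\,\omega\otimes\omega$
on $B^2$, define bounded functions on $X$ by
\[
F(\theta)(x)=\int f\,d\omega_x,\qquad
F(\Theta)(x)=\int f'\,d(\omega_x\otimes\omega_x).
\]
Thus $\Lambda\theta=F(\theta)\bar\nu$ and
$F(\theta\otimes\theta')=F(\theta)F(\theta')$. We write $\norm\cdot_1$ for the
norm of $L^1(\bar\nu)$.

Fix $\alpha\in\Delta$. The fibres of $B\to G/P_\alpha$ are called
\emph{$\alpha$-panels}. Let $Z_\alpha=P_\alpha/P$, and let $\bar N_\alpha$ be the
unipotent radical of the parabolic subgroup opposite to $P_\alpha$. The map
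$(v,z)\mapsto vz$ is a diffeomorphism from $\bar N_\alpha\times Z_\alpha$ onto an
open dense union of panels $\Omega_\alpha\subset B$. For $g\in G$, we call $z$
the \emph{fibre coordinate of $gvz$ in the chart $g$}.

\begin{definition}
The \emph{swap} $\Sigma_\alpha^g$ is the involution of $(g\Omega_\alpha)^2$ given
by
\[
\Sigma_\alpha^g(gvz,\,gv'z')=(gvz',\,gv'z).
\]
\end{definition}

\begin{proposition}\label{prop:swap}
There is an integer $j_0=j_0(G)$ with the following property. Let $g$ range over
a compact subset of $G$, and let $\Theta$ be a smooth measure with
$g^{-1}\supp\Theta$ in a fixed compact subset of $\Omega_\alpha^2$. Then
\[
\norm{F(\Theta)-F(\Sigma_\alpha^g\Theta)}_1\ll\tau^{1/3}\norm\Theta_{C^{j_0}}.
\]
\end{proposition}

Fix a smooth positive probability measure $\psi$ on $Z_\alpha$. The next lemma
plays the role of the Mautner phenomenon.

\begin{lemma}\label{lem:product}
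Let $E\subset\bar N_\alpha$ be compact. For each smooth
$f:Z_\alpha\to\mathbb C$ there is a function $h_f$ on $X$, with
$|h_f|\le4\norm f_\infty$, such that every smooth measure $\phi$ on
$\bar N_\alpha$ supported in $E$ satisfies
\[
\norm{F(\phi*(f\psi))-h_f\,F(\phi*\psi)}_1
\ll_E\tau^{1/3}\norm f_\infty\norm\phi_{C^1}.
\]
\end{lemma}

\begin{proof}
It suffices to treat continuous $f$ with $0\le f\le1$, and to find $h_f$ with
values in $[0,1]$. Put $\beta_0=\Lambda\psi$ and $\beta_1=\Lambda(f\psi)$, so
that $0\le\beta_1\le\beta_0$. For a probability measure $\chi$ on $\bar N_\alpha$,
define
\[
I(\chi)=\int\Bigl(\frac{d(\chi*\beta_1)}{d(\chi*\beta_0)}\Bigr)^2d(\chi*\beta_0).
\]
The function $(u,v)\mapsto u^2/v$ is homogeneous of degree one and Lipschitz on
the cone $0\le u\le v$. So this integral is a Lipschitz function of the two
measures in total variation. It is unchanged if both are translated by the same
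element of $G$.

Fix $\chi$ smooth, compactly supported, and with positive density on $E$. Put
$t=\log(1/\tau)$ and $s=\exp(t\sum_{\alpha'\ne\alpha}H_{\alpha'})$. Let $\chi'$ be
the image of $\chi$ under $v\mapsto svs^{-1}$. The element $s$ acts trivially on
$Z_\alpha$, so $\norm{s^{-1}\beta_i-\beta_i}\ll t\tau$ by \eqref{eq:Lambda}. Since
$\chi'*\beta_i=s(\chi*s^{-1}\beta_i)$, we get $I(\chi')=I(\chi)+O(t\tau)$. On the
other hand, $\chi'$ is supported within $O(\tau)$ of the identity. So
$\norm{\chi*\chi'-\chi}\ll\tau$, and therefore
\[
I(\chi')-I(\chi*\chi')\ll t\tau.
\]

Let $v$ and $y$ be independent, with laws $\chi$ and $\chi'*\beta_0$. Take
versions with values in $[0,1]$ of
\[
h'=\frac{d(\chi'*\beta_1)}{d(\chi'*\beta_0)},\qquad
h_f=\frac{d(\chi*\chi'*\beta_1)}{d(\chi*\chi'*\beta_0)}.
\]
Then $h_f(vy)=\EE[h'(y)\mid vy]$. By Pythagoras,
\[
\EE|h'(y)-h_f(vy)|^2=I(\chi')-I(\chi*\chi')\ll\tau^{2/3}.
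\]
Consequently
\[
\norm{\phi*\chi'*\beta_1-h_f\cdot(\phi*\chi'*\beta_0)}
\le\norm{d\phi/d\chi}_\infty\,\EE|h'(y)-h_f(vy)|\ll\tau^{1/3}\norm\phi_{C^1}.
\]
Replace $\phi*\chi'$ by $\phi$, and then use \eqref{eq:Lambda} to replace
$\phi*\beta_1$ and $\phi*\beta_0$ by $\Lambda(\phi*(f\psi))$ and
$\Lambda(\phi*\psi)$. Each replacement costs $O(\tau\norm\phi_{C^1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:swap}]
The group $A\bar N$ acts on $\bar N_\alpha\times Z_\alpha$ by product maps, so
$\Sigma_\alpha^g=\Sigma_\alpha^k$ when $g\in kA\bar N$. As $\PP$ is
$K$-invariant, we may assume $g=e$. Suppose first that
$\Theta=(\phi*(f\psi))\otimes(\phi'*(f'\psi))$. By Lemma~\ref{lem:product}, both
$F(\Theta)$ and $F(\Sigma_\alpha^e\Theta)$ differ from
$h_fh_{f'}F(\phi*\psi)F(\phi'*\psi)$ in $L^1$ by
\[
O\bigl(\tau^{1/3}\norm f_\infty\norm{f'}_\infty
\norm\phi_{C^1}\norm{\phi'}_{C^1}\bigr).
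\]
A partition of unity and Fourier expansion in products of coordinate patches
write a general $\Theta$ as a series of such measures. If $j_0$ is large, the
errors sum to $O(\tau^{1/3}\norm\Theta_{C^{j_0}})$.
\end{proof}

\section{Swaps and the pair estimate}\label{sec:pairs}

In this section and the next we also assume $\ov(\bar\nu)\le\tau$. Let
\[
\Pi=\int\omega_x\otimes\omega_x\,d\bar\nu(x),\qquad c_1=\frac1{6(\ell+2)}.
\]

\begin{theorem}[Pair estimate]\label{thm:pair}
For every $T\ge1$,
\[
\Pi\bigl\{(\xi,\xi'):d(\xi_\alpha,\xi'_\alpha)\ge e^{-T}
\text{ for all }\alpha\in\Delta\bigr\}\ll T^{r+1}\tau^{c_1}.
\]
\end{theorem}

\subsection{The geometry of swaps}

\begin{lemma}\label{lem:separate}
If $\xi_\alpha\ne\xi'_\alpha$, then for a nonempty open set of $g\in G$ the
points $\xi,\xi'$ lie in $g\Omega_\alpha$ and have different fibre coordinates.
\end{lemma}

\begin{proof}
Call two points equivalent if their fibre coordinates agree in every chart
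containing both. The charts containing a given point form an open dense subset
of $G$. By continuity, we have therefore defined an equivalence relation, and it
is $G$-invariant. Its classes are the fibres of $G/P\to G/P'$ for a subgroup
$P'\supset P$, which must be a standard parabolic subgroup. Distinct points of
$Z_\alpha$ are inequivalent, so $P'\not\supset P_\alpha$. Hence
$P'\subset Q_\alpha$. Thus one chart separates $\xi$ from $\xi'$, and so do all
nearby charts.
\end{proof}

A \emph{motion at} $z\in B^2$ is a family
$\Phi_t=\Sigma_{\alpha_1}^{g_1(t)}\circ\dots\circ\Sigma_{\alpha_j}^{g_j(t)}$,
with the $g_i$ smooth, which is defined near $z$ for small $t$ and has
$\Phi_0=\mathrm{id}$ near $z$.

\begin{lemma}[Local transitivity]\label{lem:transitive}
For every $z\in\Oo$, the velocities $\partial_t\Phi_t(z)|_{t=0}$ of the motions
at $z$ span $T_z\Oo$.
\end{lemma}

\begin{proof}
Let $\Tt_z$ be their span. Conjugation by $G$ permutes the swaps, so $\Tt$ is a
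$G$-invariant distribution on $\Oo$. It is locally spanned by velocity fields of
motions. Conjugating a motion by a composition of swaps gives another motion.
So every $\Phi_t$ preserves $\Tt$, and differentiating in $t$ shows that $\Tt$ is
closed under brackets. (This is the argument behind the orbit theorem
\cite{Su}.)

Take $z=(\xi,\xi')=(P,w_0P)$, fix $\alpha$, and put
$\xi^*=s_\alpha P\in Z_\alpha$. We claim that $\xi^*_\alpha\ne\xi'_\alpha$.
Otherwise $s_\alpha w_0$ lies in the Weyl group of $\Delta\setminus\{\alpha\}$,
and so preserves the coefficient of $\alpha$ in every root. As $G$ is simple of
rank at least two, $\alpha$ has a neighbour $\alpha'$ in the Dynkin diagram. Then
$s_\alpha w_0$ keeps both $\alpha$ and $\alpha+\alpha'$ positive. But the
positive roots that $s_\alpha w_0$ keeps positive are multiples of $-w_0\alpha$.
This proves the claim.

For a chart $g$ containing $Z_\alpha$ and $\xi'$, let $\zeta(g)$ be the point of
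$Z_\alpha$ with the same fibre coordinate as $\xi'$. It is the first component of
$\Sigma_\alpha^g(z)$. By Lemma~\ref{lem:separate}, some $g$ has
$\zeta(g)\ne\xi^*$. The group $\bar U=\bar N\cap P_\alpha$ fixes $\xi'$ and acts
simply transitively on $Z_\alpha\setminus\{\xi^*\}$. In particular
$\zeta(ug)=u\zeta(g)$ for $u\in\bar U$. So we may choose $g$ with
$\zeta(g)=\xi$, and then $\Sigma_\alpha^g(z)=z$. For $Y$ in the Lie algebra of
$\bar U$, the motion $\Sigma_\alpha^{\exp(tY)g}\circ\Sigma_\alpha^g$ sends $z$ to
a pair with first component $\exp(tY)\xi$.

The subspace $\Tt_z$ of $T_\xi B\oplus T_{\xi'}B\cong\bar\fn\oplus\fn$ is
$A$-invariant, and the two summands have no weight in common. Hence $\Tt_z$
contains $T_\xi Z_\alpha\oplus0$. By $G$-invariance, $\Tt$ contains the directions
of all panels in the first factor at every point of $\Oo$. Swaps commute with
exchanging the two factors, so the same holds in the second factor. The Lie
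algebras of the $P_\alpha$ generate $\fg$, so these directions generate $T\Oo$
under brackets.
\end{proof}

\begin{corollary}\label{cor:constant}
If $\Theta$ is smooth, has total mass zero, and is supported in a fixed compact
subset of $\Oo$, then $\norm{F(\Theta)}_1\ll\tau^{1/3}\norm\Theta_{C^{j_0}}$.
\end{corollary}

\begin{proof}
Let $z_0\in\Oo$. Composing motions, we get a family $\Phi_t$, with
$t\in\mathbb R^{\dim\Oo}$ small, such that $(t,z)\mapsto(z,\Phi_t(z))$ is a local
diffeomorphism at $(0,z_0)$. Let $O$ be a small neighbourhood of $z_0$, and fix
a smooth probability measure $\Theta'$ with compact support in $O$.

For any smooth $\Theta$ with compact support in $O$, write the pullback of
$\Theta\otimes\Theta'$ under this diffeomorphism as $d\Theta_t(z)\,dt$. The
$\Theta_t$ are supported in $O$, vanish unless $t$ is small, and have
$C^{j_0}$ norm $O(\norm\Theta_{C^{j_0}})$. Comparing the two marginals gives
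\[
\Theta-\Theta(B^2)\,\Theta'=\int(\Theta_t-\Phi_t\Theta_t)\,dt.
\]
Apply Proposition~\ref{prop:swap} to each of the swaps that make up $\Phi_t$. We
obtain
$\norm{F(\Theta)-\Theta(B^2)F(\Theta')}_1\ll\tau^{1/3}\norm\Theta_{C^{j_0}}$. Since
$\Oo$ is connected, a partition of unity and finitely many chains of overlapping
neighbourhoods finish the proof.
\end{proof}

\subsection{Pairs at unit scale}

Let $U=\{(\xi,\xi')\in B^2:\xi_\alpha\ne\xi'_\alpha\text{ for all }\alpha\}$.

\begin{proposition}\label{prop:unit}
For every compact $\Cc\subset U$, we have $\Pi(\Cc)\ll_\Cc\tau^{c_1}$.
\end{proposition}

\begin{proof}
For functions on $X$, write $f\approx f'$ if $\norm{f-f'}_1\ll\tau^{1/3}$.

\textbf{Step 1: opposite pairs.} Let $\theta_1,\theta_2$ be smooth probability
measures on $B$ with $\supp(\theta_1\otimes\theta_2)\subset\Oo$. Put
$h=F(\theta_1)F(\theta_2)$. We show that
\begin{equation}\label{eq:opposite}
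\norm h_1\ll\tau^{1/6}.
\end{equation}
The points opposite to all of $\supp\theta_1$ form a nonempty open set. So, given
$\xi\in B$, there is a smooth probability measure $\theta'$ whose support is
opposite both to $\supp\theta_1$ and to a closed neighbourhood of $\xi$. For
smooth $\theta$ supported in that neighbourhood, two applications of
Corollary~\ref{cor:constant} give
\[
hF(\theta)\approx F(\theta_1)F(\theta')F(\theta)\approx\theta(B)\,hF(\theta_1).
\]
By a partition of unity, $hF(\theta)\approx\theta(B)hF(\theta_1)$ for all
$\theta$ of bounded $C^{j_0}$ norm. Taking $\theta=g\omega$ and $\theta=\omega$
gives $hF(g\omega)\approx h$, uniformly for $g\in D_1$. Note also that
$F(g\omega)\gg1$ for such $g$.

The measure $h\bar\nu$ is obtained from
$(\Lambda\theta_1,\Lambda\theta_2,\Lambda\omega)$ by applying the function
$(u_1,u_2,v)\mapsto u_1u_2/v$ to densities. This function is homogeneous of
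degree one and Lipschitz on the cone $0\le u_i\le Cv$. By \eqref{eq:Lambda}, for
$g\in D_1$ the measure $g(h\bar\nu)$ is therefore within $O(\tau)$ of
\[
\frac{F(g\theta_1)F(g\theta_2)}{F(g\omega)}\,\bar\nu.
\]
The numerator is $\approx h$ by Corollary~\ref{cor:constant}, and
$h/F(g\omega)\approx h$. Hence $\norm{g(h\bar\nu)-h\bar\nu}\ll\tau^{1/3}$. Choose
$C$ so that $\beta=h\bar\nu/C\le\bar\nu$, and take $m$ from
Lemma~\ref{lem:T}(a). Then
\[
\norm\beta\le\norm{\beta\wedge m}+\norm{\beta-m}\le\ov(\bar\nu)+O(\tau^{1/6}),
\]
which proves \eqref{eq:opposite}.

\textbf{Step 2: general pairs.} Fix $(\xi,\xi')\in U$. Say that $\zeta\in B$
\emph{has order $j$} if, for every neighbourhood $O''$ of $\zeta$, there are
neighbourhoods $O$ of $\xi$ and $O'$ of $\xi'$ such that
\[
\bigl(\omega_x(O)\,\omega_x(O')\bigr)^j\le C\omega_x(O'')+E(x),
\qquad E\approx0.
\]
The neighbourhoods and constants must be independent of the $\tau$-family. Both
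$\xi$ and $\xi'$ have order $1$.

Suppose that $\zeta,\zeta'$ have orders $j,j'$, and that a swap $\Sigma$ sends
$(\zeta,\zeta')$ to a pair with first component $\zeta''$. Then $\zeta''$ has
order $j+j'$. Indeed, given $O''\ni\zeta''$, choose a smooth $\Theta\ge0$ with
compact support in the domain of $\Sigma$, equal to $\omega\otimes\omega$ on a
neighbourhood $O_1\times O_2$ of $(\zeta,\zeta')$, and with $\Sigma\Theta$
supported in $O''\times B$. Then Proposition~\ref{prop:swap} gives
\[
\omega_x(O_1)\omega_x(O_2)\le F(\Theta)\approx F(\Sigma\Theta)\le C\omega_x(O'').
\]

Take a reduced word $w_0=s_{\alpha_1}\cdots s_{\alpha_\ell}$ and put
$\zeta_0=\xi$. Given $\zeta_{i-1}$, use Lemma~\ref{lem:separate} to choose a
chart for $\alpha_i$ that contains $\zeta_{i-1}$ and in which $\xi,\xi'$ have
different fibre coordinates. One of these two coordinates differs from that of
$\zeta_{i-1}$. Swapping with the corresponding point gives
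$\zeta_i\ne\zeta_{i-1}$ in the same $\alpha_i$-panel, of order $i+1$. Since
$Ps_{\alpha_1}P\cdots Ps_{\alpha_\ell}P=Pw_0P$, the point $\zeta_\ell$ is opposite
to $\xi$. So, for small enough neighbourhoods, \eqref{eq:opposite} gives
\[
\int\bigl(\omega_x(O)\omega_x(O')\bigr)^{\ell+2}d\bar\nu
\ll\int\omega_x(O)\omega_x(O'')\,d\bar\nu+\tau^{1/3}\ll\tau^{1/6}.
\]
By H\"older's inequality, $\Pi(O\times O')\ll\tau^{c_1}$. Finitely many such sets
cover $\Cc$.
\end{proof}

\subsection{Pairs at exponentially small scales}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $U_T$ be the set in the statement, and put $j(g)=\sup J_g$. If $g\in Ke^HK$
with $H$ in the closed Weyl chamber, then $j(g)=e^{2\rho(H)}$. The Haar density
in Cartan coordinates is $O(e^{2\rho(H)})$, so
\begin{equation}\label{eq:volume}
\int_{D_L}j(g)^{-1}\,dg\ll L^r\qquad(L\ge1).
\end{equation}

\textbf{Step 1: magnifying a pair.} We find a compact $\Cc\subset U$ and a
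constant $c_0>0$, both independent of $T$, such that the sets
\[
E_g=\{(\xi,\xi')\in g\Cc:\ J_g(\xi),J_g(\xi')\ge c_0j(g)\}
\]
satisfy
\begin{equation}\label{eq:cover}
\vol\{g\in D_{CT}:(\xi,\xi')\in E_g\}\gg1\qquad\text{for all }(\xi,\xi')\in U_T.
\end{equation}
Fix a compact subset of $\bar NP/P$ of $\omega$-measure greater than $1/2$. Any
two points of $B$ lie in a common $K$-translate of it. So we can write
$\xi=g_0P$ and $\xi'=g_0\exp(Y)P$, where $g_0$ is bounded,
$Y=\sum_{\gamma>0}Y_\gamma$ with $Y_\gamma\in\fg_{-\gamma}$, and all
$\norm{Y_\gamma}\le b_0$ for a constant $b_0$.

We have $\exp Y\in Q_\alpha$ exactly when $Y_\gamma=0$ for all $\gamma$ with
$\gamma(H_\alpha)>0$. So if $(\xi,\xi')\in U_T$, then for each $\alpha$ some such
$\gamma$ has $\norm{Y_\gamma}\gg e^{-T}$. The set of $H$ in the closed chamber
with $e^{\gamma(H)}\norm{Y_\gamma}\le b_0$ for all $\gamma$ is therefore compact,
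contains $0$, and has diameter $O(T)$. Choose $H$ in this set maximising
$\sum_\alpha\alpha(H)$. We cannot add a positive multiple of $H_\alpha$ to $H$.
So, for each $\alpha$, some $\gamma$ with $\gamma(H_\alpha)>0$ has
$e^{\gamma(H)}\norm{Y_\gamma}=b_0$.

Put $g=g_0e^H$. Then
\[
g^{-1}(\xi,\xi')=\Bigl(P,\ \exp\Bigl(\sum_\gamma e^{\gamma(H)}Y_\gamma\Bigr)P\Bigr)
\]
lies in a fixed compact set $\Cc_0\subset U$. Both $Y$ and $\Ad(e^{-H})Y$ are
bounded, so computing Jacobians in $\bar\fn$ gives
$J_g(\xi)\asymp J_g(\xi')\asymp e^{2\rho(H)}\asymp j(g)$. For $g'\in gD_1$ we have
$J_{g'}\asymp J_g$. Hence \eqref{eq:cover} holds with $\Cc=D_1\Cc_0$.

\textbf{Step 2: comparing the scales.} The map
$\theta\mapsto\theta\otimes\theta/\norm\theta$ on positive measures is
$3$-Lipschitz in total variation. Apply it to the fibres over $X$ of the two
measures in \eqref{eq:joint}, and integrate over $X$. This gives
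\[
\Bigl\lVert g\Pi-\int\frac{J_g\omega_x\otimes J_g\omega_x}{\int J_g\,d\omega_x}
\,d\bar\nu(x)\Bigr\rVert\le3(1+|g|)\tau.
\]
The denominator is at most $j(g)$. Evaluating on $E_g\subset g\Cc$, we find
\[
c_0^2\,j(g)\,\Pi(E_g)\le\Pi(\Cc)+3(1+|g|)\tau.
\]
By \eqref{eq:cover}, \eqref{eq:volume} and Proposition~\ref{prop:unit},
\[
\Pi(U_T)\ll\int_{D_{CT}}\Pi(E_g)\,dg\ll T^r(\tau^{c_1}+T\tau).\qedhere
\]
\end{proof}

\section{Factor maps via the pair estimate}\label{sec:factor}

\begin{proposition}\label{prop:factor}
There is a $K$-invariant set $W$ with a $\tau^{-c}$-factor such that
$\bar\nu(X\setminus W)\ll\tau^c$.
\end{proposition}

We may assume that $\tau$ is small, since otherwise $W=\varnothing$ works. Put
$T=\tau^{-c_1/(r+2)}$. Then $\tau\le1/T$, and the bound in
Theorem~\ref{thm:pair} is $O(1/T)$. On $\Qq$ consider the kernel
\[
\kk(q,q')=\frac1T\int_0^T\exp\bigl(-e^{2t}d(q,q')^2\bigr)\,dt.
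\]
It is an average of Gaussian kernels, so it is positive definite. Write
$\langle\theta,\theta'\rangle_\kk=\iint\kk\,d\theta\,d\theta'$, and let
$\norm\cdot_\kk$ be the associated norm. We have $0\le\kk\le1$. Also
$\kk\ge1/e$ where $d\le e^{-T}$, and $\kk\le(t+1)/T$ where $d\ge e^{-t}$, for
$t\ge0$. Multiplying $d$ by a constant shifts the variable of integration, so
\begin{equation}\label{eq:kernel}
|\kk(gq,gq')-\kk(q,q')|\ll(1+|g|)/T.
\end{equation}

Let $\omega_x^\alpha$ be the image of $\omega_x$ in $G/Q_\alpha$. Put
$u_\alpha(x)=\norm{\omega_x^\alpha}_\kk$ and $u_0=1/(5\sqrt r)$. By
Theorem~\ref{thm:pair} and Markov's inequality, $\sum_\alpha u_\alpha^2\ge1/(2e)$
outside a set of measure $O(1/T)$. Hence
\begin{equation}\label{eq:atom}
\bar\nu\{x:\max_\alpha u_\alpha(x)\le2u_0\}\ll1/T.
\end{equation}

\begin{lemma}\label{lem:variance}
Let $(\xi,x)$ have law $\PP$. Let $w$ be an independent random element of $D_L$,
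$L\ge1$, whose law is left $K$-invariant. Then the law of $(w\xi,wx)$ is within
$2L\tau$ of $\PP$, and
\[
\EE\norm{w\omega_x^\alpha-\omega_{wx}^\alpha}_\kk^2\ll L/T.
\]
\end{lemma}

\begin{proof}
The measure $\EE[w\omega]$ is $K$-invariant, so $\EE J_w=1$. The first claim thus
follows from \eqref{eq:joint}. For the second, put
$I=\int u_\alpha^2\,d\bar\nu$ and expand the square. By \eqref{eq:kernel},
$\EE\norm{w\omega_x^\alpha}_\kk^2=I+O(L/T)$. By the first claim,
$\EE\norm{\omega_{wx}^\alpha}_\kk^2=I+O(L\tau)$. Given $(w,x)$, the point
$w\xi_\alpha$ has law $w\omega_x^\alpha$. So the first claim also gives
\[
\EE\langle w\omega_x^\alpha,\omega_{wx}^\alpha\rangle_\kk
=\EE\langle\delta_{w\xi_\alpha},\omega_{wx}^\alpha\rangle_\kk
=\EE\langle\delta_{\xi_\alpha},\omega_x^\alpha\rangle_\kk+O(L\tau)=I+O(L\tau).
\qedhere
\]
\end{proof}

The continuous function $q\mapsto\langle\delta_q,\omega_x^\alpha\rangle_\kk$ has
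$\omega_x^\alpha$-mean $u_\alpha(x)^2$. Let $\pi_\alpha(x)$ be the first point of
a fixed dense sequence in $G/Q_\alpha$ at which it is at least
$u_\alpha(x)^2/2$. Put $n=\sqrt T$.

\begin{lemma}\label{lem:predict}
We have
$\PP\{u_\alpha(x)\ge u_0\text{ and }d(\pi_\alpha(x),\xi_\alpha)>3e^{-n/2}\}\ll T^{-1/4}$.
\end{lemma}

\begin{proof}
Take $w=k\exp(n\sum_{\alpha'}H_{\alpha'})k'$, with $k,k'$ independent and uniform
in $K$. Put $q=kQ_\alpha$ and $y=wx$. The point $k'\xi$ has law $\omega$, and the
diagonal factor contracts $\bar\fn$ by $e^{-n}$. By \eqref{eq:tail},
\begin{equation}\label{eq:contract}
d(w\xi_\alpha,q)\le e^{-n/2}\quad\text{with probability }1-O(e^{-cn}).
\end{equation}
On the event that $u_\alpha(y)\ge u_0$ and $d(\pi_\alpha(y),q)>2e^{-n/2}$, we have
\[
\frac{u_0^2}2\le\langle\delta_{\pi_\alpha(y)},\omega_y^\alpha\rangle_\kk
\le\norm{\omega_y^\alpha-w\omega_x^\alpha}_\kk+\frac{n+1}T
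+(w\omega_x^\alpha)\{d(\cdot,q)>e^{-n/2}\}.
\]
The right side has expectation $O(T^{-1/4})$, by Lemma~\ref{lem:variance} and
\eqref{eq:contract}. So this event has probability $O(T^{-1/4})$. Together with
\eqref{eq:contract}, this proves the estimate for $(w\xi,wx)$. The law of that
pair is within $O(n\tau)$ of $\PP$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
\textbf{Step 1: choosing the type.} Put $L=c\log T$, with $c$ so small that
$\vol(D_{L+1})\ll T^{1/8}$. Let $w$ be uniform in $D_{L+1}$. By
Lemma~\ref{lem:variance} and \eqref{eq:kernel},
$\EE|u_\alpha(wx)-u_\alpha(x)|\ll T^{-1/4}$. Averaging over thresholds, we find
$u\in[u_0,2u_0]$ such that
\[
\{\alpha:u_\alpha(x)>u\}=\{\alpha:u_\alpha(wx)>u\}
\]
with probability $1-O(T^{-1/4})$. Order $\Delta$, and put
$\pi_0(x)=\pi_\alpha(x)$ for the first $\alpha$ with $u_\alpha(x)>u$. If there is
none, give $\pi_0(x)$ a fixed value.

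Apply \eqref{eq:atom}, and apply Lemma~\ref{lem:predict} to both $(\xi,x)$ and
$(w\xi,wx)$. With probability $1-O(T^{-1/4})$, there is a single $\alpha$ for
which $\pi_0(x)$ and $\pi_0(wx)$ are within $3e^{-n/2}$ of $\xi_\alpha$ and
$w\xi_\alpha$ respectively. Elements of $D_{L+1}$ have Lipschitz constant
$T^{O(1)}$, so on this event
\begin{equation}\label{eq:most}
d\bigl(w^{-1}\pi_0(wx),\pi_0(x)\bigr)<e^{-n/3}.
\end{equation}

\textbf{Step 2: from most group elements to all.} Let $W$ be the set of $x$ for
which some $q\in\Qq$ satisfies
\[
\vol\{g\in D_{L+1}:d(g^{-1}\pi_0(gx),q)\ge e^{-n/3}\}<\tfrac12\vol(D_1).
\]
The set of such $q$ is open, so it suffices to test a dense sequence, and $W$ is
measurable. If $q$ works for $x$, then $kq$ works for $kx$, so $W$ is
$K$-invariant. By \eqref{eq:most} and Markov's inequality,
$\bar\nu(X\setminus W)\ll T^{-1/8}$.

Let $\pi(y)$ be the first point $q'$ of a dense sequence in $\Qq$ such that
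$d(g^{-1}\pi_0(gy),q')<2e^{-n/4}$ for more than half of the $g\in D_1$. If there
is none, give $\pi(y)$ a fixed value. Let $x\in W$, with $q$ as above, and let
$h\in D_L$. Since $D_1h\subset D_{L+1}$, we have
$d(g^{-1}\pi_0(ghx),hq)<e^{-n/4}$ for more than half of the $g\in D_1$. So a
point $q'$ exists for $y=hx$. Two majorities intersect, and hence
$d(\pi(hx),hq)<3e^{-n/4}$. Using this for $h$ and for $e$ gives
\[
d(\pi(hx),h\pi(x))\le e^{-n/5}\qquad(x\in W,\ h\in D_L).
\]
If $R$ is a small enough power of $T$, then $G_R^{\|}\subset D_L$ and $R\le n/5$.
\end{proof}

\section{Invariant measures and almost equivariant factors}\label{sec:final}

We first record what has been proved so far.

\begin{theorem}\label{thm:core}
There is $c_2=c_2(G)\in(0,1)$ such that the following holds. Let
$0<\vartheta\le1$, and let $\nu$ be a probability measure with
$\df(\nu)\le\vartheta$ and $\ov(\nu)\le\vartheta$. Then some set $W$ with a
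$\vartheta^{-c_2}$-factor has $\nu(X\setminus W)\ll\vartheta^{c_2}$.
\end{theorem}

\begin{proof}
We may assume that $\vartheta$ is small. Theorem~\ref{thm:furst} gives a
$\tau$-family with $\tau=C\vartheta^{1/3}$ and $\ov(\bar\nu)\le\tau$. Take $W$
from Proposition~\ref{prop:factor}. Since $W$ is $K$-invariant,
$\nu(W)=(m_K*\nu)(W)\ge\bar\nu(W)-\tau$.
\end{proof}

Now let $\nu$ be any $\eps$-almost stationary probability measure. Choose a
finite invariant measure $\nu_\inv\ge0$ whose distance from $\nu$ is at most $1$
and is within $\eps$ of the infimum over all such measures. Write the Jordan
decomposition as
\[
\nu-\nu_\inv=\nu_+-\nu_-,\qquad p_\pm=\norm{\nu_\pm}.
\]
Then $\nu_+\le\nu$, $\nu_-\le\nu_\inv$ and $\norm{\nu_\inv}\le2$. By
\eqref{eq:lattice}, $\df(\nu_\pm)\le\eps$.

\begin{lemma}\label{lem:overlap}
Every finite invariant measure $m\ge0$ satisfies
\[
\norm{\nu_\pm\wedge m}\ll\eps\log(2+\norm m/\eps).
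\]
\end{lemma}

\begin{proof}
For the minus sign we may replace $m$ by $m\wedge\nu_\inv$. Put
$\beta=\nu_\pm\wedge m=m-(m-\nu_\pm)_+$. By \eqref{eq:lattice},
$\df(\beta)\le\eps$. Lemma~\ref{lem:T}(b) gives an invariant measure $\bar\beta$
with $0\le\bar\beta\le m$ and
$\norm{\beta-\bar\beta}\ll\eps\log(2+\norm m/\eps)$. The measure
$\nu_\inv\pm\bar\beta$ is nonnegative and invariant. As $0\le\beta\le\nu_\pm$,
\[
\norm{\nu-\nu_\inv}-\eps\le\norm{\nu-\nu_\inv\mp\bar\beta}
\le\norm{\nu-\nu_\inv}-\norm\beta+\norm{\beta-\bar\beta}.
\]
So $\norm\beta\le\eps+\norm{\beta-\bar\beta}$.
\end{proof}

Suppose that $p_\pm/\eps$ exceeds a large constant. By the lemma, the
probability measure $\nu_\pm/p_\pm$ has defect and overlap at most
$(\eps/p_\pm)^{1/2}$. Put $c_3=c_2/2$. Theorem~\ref{thm:core} gives a set $W_\pm$
such that
\begin{equation}\label{eq:parts}
W_\pm\text{ has a }(p_\pm/\eps)^{c_3}\text{-factor},\qquad
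\nu_\pm(X\setminus W_\pm)\ll p_\pm(\eps/p_\pm)^{c_3}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $b=1/c_3$ and $p_*=\max(p_+,p_-)$, so that $\norm{\nu-\nu_\inv}\le2p_*$. Let
$C_0$ be a large constant. If $p_*\le C_0R^b\eps$, take $W=\varnothing$.
Otherwise choose a sign with $p_\pm=p_*$, and put $W=W_\pm$. By
\eqref{eq:parts}, $W$ has an $R$-factor and $\nu_\pm(W)\ge p_*/2$. It suffices to
show that $\nu(W)\ge p_*/4$. For the plus sign this follows from $\nu_+\le\nu$.

For the minus sign write $\nu_-=f\nu_\inv$ with $0\le f\le1$. On $\{f\le1/2\}$ we
have $\nu\ge(1-f)\nu_\inv\ge\nu_-$. Let $\bar f$ be as in Lemma~\ref{lem:T}(b).
On $\{f>1/2\}$, either $\bar f\ge1/4$ or $f-\bar f\ge1/4$, so
\[
f\le4\min(f,\bar f)+16(f-\bar f)^2.
\]
The invariant measure $\bar f\nu_\inv$ has mass $p_*$. Lemmas~\ref{lem:overlap}
and~\ref{lem:T}(b) therefore give
\[
\nu_-\{f>1/2\}\ll\eps\log(2+p_*/\eps).
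\]
If $C_0$ is large, the left side is thus at most $p_*/4$. Hence
$\nu(W)\ge\nu_-(W\cap\{f\le1/2\})\ge p_*/4$. This proves \eqref{eq:main}. The
dichotomy follows because $\norm{g\nu-\nu}\le2\norm{\nu-\nu_\inv}$ for all
$g\in G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Here $\nu_\proj=\nu_+$, and the remainder is $-\nu_-$. By
Lemma~\ref{lem:overlap},
$\norm{\nu_-}=\norm{\nu_-\wedge\nu_\inv}\ll\eps\log(2+1/\eps)$. If $p/\eps$ is
large, \eqref{eq:parts} gives $W$, with $c=c_3$. Otherwise take $W=\varnothing$.
\end{proof}

\section{Growth of the injectivity radius}\label{sec:inj}

As in \cite{FG,GMSY2}, we combine the factor with a lower bound on the
discreteness radius. Assume that $G$ has trivial centre, and identify it with
$\Ad(G)\subset\End(\fg)$. Let $X=G/\Gamma$, of volume $V\le\infty$. Write
$\Gamma_x$ for the stabiliser of $x$, and put
$\iota(x)=\min(1,\inf_{\gamma\in\Gamma_x\setminus\{e\}}\norm{\gamma-1})$.

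Gelander, Levit and Margulis \cite[Theorem~1.5]{GLM} give a compactly supported
$K$-bi-invariant probability measure $\mu$ and a function
$u\asymp\iota^{-\varkappa}$, $\varkappa>0$, such that
\begin{equation}\label{eq:drift}
\int u(gx)\,d\mu(g)\le(1-c)u(x)+C.
\end{equation}
The measure and the constants depend only on $G$. Since $u(gx)\ll u(x)$ for
$g\in D_1$, we may mix into $\mu$ a small multiple of the uniform measure on
$D_1$. So we may assume that $\mu$ is admissible.

\begin{proposition}\label{prop:inj}
There is $c=c(G)>0$ such that, for $2\le n\le c\log V$, the measure $\nu_n$ of
\eqref{eq:cesaro} satisfies
\[
\nu_n\{x:\Gamma_x\cap G^{\|}_{n^c}\ne\{e\}\}\ll u(x_0)\,n^{-c}.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large. The measure $\nu_n$ is $K$-invariant, and
$\int u\,d\nu_n\ll u(x_0)$ by \eqref{eq:drift}. It is supported in $D_{Cn}x_0$,
so $\ov(\nu_n)\le e^{C'n}/V\le2/n$. By Theorem~\ref{thm:core}, a set $W$ of
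measure $1-O(1/R_1)$ has an $R_1$-factor $\pi$, where $R_1=(n/2)^{c_2}$.

Fix $\alpha$. Let $b_1$ be a large constant, chosen below. Put
$a=\exp(b_1\log R\cdot H_\alpha)$, where $R$ is a power of $n$ so small that
$R\norm a\le R_1$. Let $x$ have law $\nu_n$, let $k,k'$ be independent and
uniform in $K$, and put $w=kak'$. By Theorem~\ref{thm:furst} and the first claim
of Lemma~\ref{lem:variance}, the law of $wx$ is within $O(n^{-1/3}\log n)$ of
$\nu_n$. So it suffices to bound, for each $\alpha$, the probability that
$\pi(wx)\in G/Q_\alpha$ and that $\Gamma_{wx}\cap G_R^{\|}$ contains some
$\gamma\ne e$.

Discarding probability $O(u(x_0)R^{-c})$, we may assume that $x\in W$ and
$\iota(x)\ge1/R$. Then $\pi(x)\in G/Q_\alpha$. By \eqref{eq:tail}, we may also
assume that $k'\pi(x)=vQ_\alpha$ with $v\in\bar N$ and $\norm v\le R$.

\textbf{Step 1: $\gamma$ comes from a short element of $\Gamma_x$.} Put
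$v'=ava^{-1}$, so that $\norm{v'}\ll R$ and $w\pi(x)=kv'Q_\alpha$. Since
$\gamma wx=wx$, the element $\gamma$ moves $w\pi(x)$ by at most $2e^{-R_1}$.
Hence
\[
(kv')^{-1}\gamma\,kv'=k_1q,\qquad q\in Q_\alpha,\quad\norm q\ll R^3,
\quad k_1\in K,\quad\norm{k_1-1}\le e^{-R_1/2}.
\]
We have $\norm{a^{-1}qa}\ll\norm q$ and $\norm{a^{-1}k_1a}\le2$. As
$w=kv'av^{-1}k'$, the element $\gamma'=w^{-1}\gamma w\in\Gamma_x$ has norm
$O(R^5)$. The elements of $\Gamma_x$ of this size are $\gg R^{-6}$ apart in
$\End(\fg)$. So there are $O(R^C)$ of them, with $C$ independent of $b_1$.

\textbf{Step 2: a given element rarely stays short.} For $E\in\End(\fg)$, let
$f_E(k')$ be the component of $k'Ek'^{-1}$ in the positive eigenspaces of
$H_\alpha$. Since $G=A\bar NK$, the kernel of $E\mapsto f_E$ is a $G$-submodule.
On it $H_\alpha$ has trace zero and no positive eigenvalue, so this submodule is
trivial. It therefore consists of scalars, which are real or, if $\fg$ is a
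complex Lie algebra, complex.

Suppose $\gamma'=z+E$ with $z$ scalar and $E$ small. Then $|\det\gamma'|=1$ gives
$|z|\asymp1$, and preservation of brackets gives $|z^2-z|\ll\norm E$. So
$\norm{\gamma'-1}\ll\norm E$. It follows that $\sup\norm{f_{\gamma'}}\gg1/R$ for
every $\gamma'\in\Gamma_x\setminus\{e\}$.

The eigenvalues of $H_\alpha$ are integers, so $\norm{w\gamma'w^{-1}}\le R$
forces $\norm{f_{\gamma'}(k')}\ll R^{1-b_1}$. By \eqref{eq:sublevel}, for fixed
$x$ and $\gamma'$ this has probability $O(R^{c(2-b_1)})$. For large $b_1$, the sum
over the elements from Step~1 is $O(1/R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inj}]
If $\Gamma_x\cap G^{\|}_{n^c}=\{e\}$, the image of $x$ in $\mathcal M$ has
injectivity radius $\gg\log n$. As $\nu_n$ is supported in $D_{Cn}x_0$, this
gives (a).

For (b), let $m$ be the invariant probability measure. By invariance and
\eqref{eq:drift}, for all $j$ and $t$,
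\[
\int\min(u,t)\,dm\le\int\min\bigl((1-c)^ju+C/c,\,t\bigr)\,dm.
\]
Letting $j\to\infty$ and then $t\to\infty$ gives $\int u\,dm\ll1$. Take
$n=\lfloor c\log V\rfloor$ and integrate Proposition~\ref{prop:inj} over $x_0$
with respect to $m$. The measures $\nu_n$ average to $m$, and (b) follows.
\end{proof}

\appendix
\section{Sharpness}\label{app}

\begin{lemma}\label{lem:exclusive}
If $m$ is an invariant probability measure and $W$ has an $R$-factor, then
$m(W)\ll R^{-c}$.
\end{lemma}

\begin{proof}
There is no invariant probability measure on $\Qq$. By compactness, there are
$c_0>0$ and a finite symmetric set $E\subset G$, containing $e$, such that every
probability measure on $\Qq$ is moved at least $c_0$ in bounded-Lipschitz
distance by some element of $E$. Assume that $R$ is large and $m(W)>0$, and put
$W_j=E^jW$. For $j\le c\log R$, the map $\pi$ commutes with $E$ on $W_j$ up to
$O(e^{-R})$. Pushing forward the normalised restriction of $m$ to $W_j$, we get
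$m(W_{j+1})\ge(1+c_0/4)\,m(W_j)$. Now iterate.
\end{proof}

\begin{example}[The rate in $\eps$]
Let $X=G/\Gamma$ with $\Gamma$ a cocompact lattice, and let $m$ be the invariant
probability measure. For large $R$, no nonempty set has an $R$-factor. Otherwise
compactness would give a conjugate of $\Gamma$ fixing a point of $\Qq$, contrary
to the Borel density theorem. Fix a nonzero $f$ of mean zero with $|f|\le1/2$.
Then $(1+\eps f)m$ is $\eps$-almost stationary, and its distance from the
invariant measures is $\gg\eps$.

On the same space, let $\mu$ be finitely supported. The measures $\nu_n$ are
atomic, so they have distance at least $1$ from every invariant measure. Thus
Theorem~\ref{thm:main} fails without the nonsingularity assumption.
\end{example}

\begin{example}[The rate in $\eta$]
Let $X$ be the union of $B$ and a fixed point $*$. Let
$\nu=(1-t)\delta_*+t\nu_B$, with $\nu_B$ stationary on $B$. Then $\nu$ is
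stationary, and its distance from the invariant measures is $t$. For large $R$,
a set with an $R$-factor misses $*$, so it has measure at most $t$.
\end{example}

\begin{example}[The dependence on $R$]
Let $X=G/K$ and $x_0=K$, and let $\mu$ be uniform on $D_1$. Then $\nu_\inv=0$.
Take $x=gK$ with $|g|\le n$, and any $q\in\Qq$. Some $k\in K$ with
$\norm{\Ad k-1}\le\norm g^{-2}$ moves $g^{-1}q$ by $\gg\norm g^{-2}$. Then
$gkg^{-1}\in G_2^{\|}$ fixes $x$ and moves $q$ by more than $e^{-Cn}$. So for
$R=Cn$ every set with an $R$-factor is $\nu_n$-null. As $\eps=2/n$, the factor
$R^b$ in \eqref{eq:main} cannot be replaced by $o(R)$.
\end{example}

\begin{example}[The logarithm in Theorem~\ref{thm:decomp}]
Let $\mu$ be uniform on $D_1$. Principal congruence subgroups give quotients
$G/\Gamma$ of volume $V\to\infty$ in which $D_{2n}$ embeds, with
$n\asymp\log V$. Let $m$ be the invariant probability measure. As $G$ is not
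amenable, the density of $\sum_{i=1}^n\mu^{*i}$ is bounded uniformly in $n$. Let
$f\le1/2$ be a fixed small multiple of this density, viewed on $G/\Gamma$. Put
$t=\int f\,dm\asymp n/V$. Then $\nu=(1-f)m/(1-t)$ is $\eps$-almost stationary
with $\eps\asymp1/V$. So $t\asymp\eps\log(1/\eps)$, while $m(\supp f)\to0$.

Suppose $\nu=\nu'+\nu''+o(t)$ in total variation, with $\nu'$ invariant and
$\nu''\ge0$. Then $\nu''=(s-f)m+o(t)$ for some real $s$. Positivity on $\supp f$
gives $s\,m(\supp f)\ge t-o(t)$, so $s/t\to\infty$. Hence
$\norm{\nu''}/\eps\to\infty$, and $\nu''/\norm{\nu''}$ is within $o(1)$ of $m$. By
Lemma~\ref{lem:exclusive}, $\nu''$ cannot have a factor as in
Theorem~\ref{thm:decomp}. So no decomposition of that kind has remainder
$o(\eps\log(1/\eps))$.
\end{example}

\end{document}
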